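\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Conformal Ward identities for critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that critical site percolation on the triangular lattice has a
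stress-energy tensor. The correlations of any number of copies of the
Chelkak--Glazman--Smirnov lattice tensor with a crossing event converge to
the solutions of the conformal Ward identities with central charge zero.
The convergence holds at a power law rate, with no regularity assumption on
the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a \emph{polygon} of the triangular lattice with mesh
$\delta$, by which we mean the interior of a simple closed lattice path. Let
$u_1,\dots,u_4$ be boundary edges in counter-clockwise order; we identify
edges with their midpoints. Color the boundary sites yellow from $u_1$ to
$u_2$ and from $u_3$ to $u_4$, and blue elsewhere. Color the interior sites
by independent fair coins, and let $X$ be the indicator that a yellow path
joins the two yellow arcs. Cardy \cite{Cardy} predicted the limit of
$\bbE X$ from conformal field theory. That theory postulates a
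stress-energy tensor, a local field of dimension two whose insertion acts as
an infinitesimal change of conformal structure \cite{BPZ}. Smirnov's proof
of Cardy's formula \cite{Smirnov} leaves open whether the lattice model has
such a field. Our main theorem shows that it does.

An interior edge $e$ is the short diagonal of a rhombus $\Diamond_e$. To
\emph{flip} $e$ is to replace it by the long diagonal. Let $\chi_e$ be the
product of the colors, read as $\pm1$, of the four corners of $\Diamond_e$.
The field $t_e$ is the effect of the flip plus $\chi_e/4$. Precisely, for a
set $E=\{e_1,\dots,e_n\}$ of edges with disjoint rhombi, put
\begin{equation}\label{eq:tdef}
\langle t_{e_1}\cdots t_{e_n}X\rangle
=\sum_{S\subset E}\bbE\Big[X^S\prod_{e\in E\setminus S}
\big(\tfrac14\chi_e-1\big)\Big],
\end{equation}
where $X^S$ is $X$ evaluated after the edges of $S$ are flipped. With
$\tau=e^{2\pi i/3}$, the lattice tensor at a site $x$ is
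\[
T^\delta(x)=-\frac{4\pi}{3\sqrt3\,\delta^2}\sum_{k=0}^2\tau^k\,
t_{[x,x+\delta\tau^k]} .
\]

For $a=(a_1<a_2<a_3<a_4)$, Cardy's function is
\[
W_0(a)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\int_0^q\frac{ds}{(s(1-s))^{2/3}},
\qquad q=\frac{(a_2-a_1)(a_4-a_3)}{(a_3-a_1)(a_4-a_2)} .
\]
The Ward identities with central charge zero are the recursion
\begin{multline}\label{eq:ward}
W_n(y_1,\dots,y_n;a)=\bigg[\sum_{l=2}^n\Big(\frac{2}{(y_1-y_l)^2}
+\frac{\partial_{y_l}}{y_1-y_l}\Big)\\
+\sum_{k=1}^4\frac{\partial_{a_k}}{y_1-a_k}\bigg]W_{n-1}(y_2,\dots,y_n;a).
\end{multline}
A polygon with marked boundary edges $u_j$ and marked sites $x_i$ is
\emph{$\eps$-regular of size $R$} if there is a conformal map $g$ onto the
unit disk $\bbD$ such that $\dist(g^{-1}(0),\partial\Omega)=R$, the images
of the marked points are at mutual distance at least $\eps$, and
$|g(x_i)|\le1-\eps$ for all $i$.

\begin{theorem}\label{thm:ward}
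For every $n\ge1$ there exists $c>0$ with the following property. Let
$(\Omega,u_1,\dots,u_4,x_1,\dots,x_n)$ be $\eps$-regular of size $R$, and
let $\psi$ map $\Omega$ conformally onto the upper half-plane $\bbH$ so that
the points $a_k=\psi(u_k)$ are finite and increasing. As $\delta/R\to0$,
\begin{multline*}
\langle T^\delta(x_1)\cdots T^\delta(x_n)X\rangle\\
=W_n\big(\psi(x_1),\dots,\psi(x_n);a\big)\prod_{i=1}^n\psi'(x_i)^2
+O\big(R^{-2n}(\delta/R)^c\big),
\end{multline*}
with a constant that depends only on $n$ and $\eps$.
\end{theorem}

\noindent The limit is not trivial. For instance,
\[
W_1(y;a)=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}\,
\frac{\prod_{j<k}(a_k-a_j)^{1/3}}{\prod_k(y-a_k)} .
\]

A flip changes $X$ only on a four-arm event, so arm estimates bound
$\langle t_eX\rangle$ by $\delta^{5/4+o(1)}$. The true order $\delta^2$
comes from cancellation. Our second theorem shows that this cancellation
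takes place for every boundary coloring, and that the tensor is
asymptotically traceless.

\begin{theorem}\label{thm:trace}
There exist $C,c>0$ such that the following holds. Color the boundary of a
polygon $\Omega$ in any way. Let $Y$, with $|Y|\le1$, be a function of the
pairing of boundary edges by the interfaces, and let $\rho\ge10\delta$. If
$e_1,\dots,e_n$ are at distance at least $\rho$ from each other and from
$\partial\Omega$, and $\dist(x,\partial\Omega)\ge\rho$, then
\[
|\langle t_{e_1}\cdots t_{e_n}Y\rangle|\le C^n(\delta/\rho)^{2n},\qquad
\Big|\sum_{k=0}^2\langle t_{[x,x+\delta\tau^k]}Y\rangle\Big|
\le C(\delta/\rho)^{2+c}.
\]
\end{theorem}

The field $t_e$ is due to Chelkak, Glazman and Smirnov \cite{CGS}, who
define it for the loop $O(n)$ models by differentiating the integrable
weights of Nienhuis \cite{Nienhuis} (see Remark~\ref{rem:cgs}). They
conjecture that it converges to the stress-energy tensor of the continuum
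theory, and they prove this for the critical Ising model by expressing it
through free fermions. Their Conjecture~T is written for at most two marked
boundary points, where both sides are zero for percolation.
Theorem~\ref{thm:ward} settles the percolation problem for four marked
points, the first case in which it has content. We do not identify the limit
for more marked points, and we do not treat other loop weights.

Hongler, Kyt\"ol\"a and Viklund \cite{HKV} constructed lattice Virasoro
generators for the Ising model and the Gaussian free field. We know of no
earlier convergence theorem for the tensor of \cite{CGS} in a model which is
not free. Tensors of central charge zero have been built directly in the
continuum from conformal restriction \cite{FW,DRC}. For percolation, scaling
limits are known for the pivotal measure \cite{GPS}, the spin field
\cite{Camia}, and the energy field with its logarithmic partner \cite{CF}.
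These are normalized by the one-arm or four-arm probability, up to a
logarithm.

Our method comes from the proof by Mendelson, Nachmias and Watson
\cite{MNW} of a power law rate in Cardy's formula; another proof of such a
rate is in \cite{BCL}. They reflect an approximately holomorphic observable
until it is doubly periodic, and recover it from its $\dbar$-derivative by a
Cauchy formula with an elliptic kernel. They bound that derivative by
shifting the domain. We apply this scheme to the observable of Khristoforov
and Smirnov \cite{KS} with the fields $t_e$ inserted. Each insertion adds a
point mass to the $\dbar$-derivative, and its mass is exactly a discrete
derivative of the observable with one insertion fewer. The Cauchy formula
then becomes the Ward identity.

Two further steps are needed. First, the error in the Cauchy formula must be
smaller than $\delta^{2n}$. We bound it by a small multiple of the quantity
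being estimated, and induct on the scale. Second, discrete derivatives must
converge. In a rough domain one shift gains only a small power, but we show
that these gains accumulate under repeated shifts. A similar iteration is
familiar in elliptic regularity \cite[Chapter~5]{CC}.

\section{Set-up and notation}\label{sec:setup}

From now on $\delta=1$ and the sites are $\bbZ+e^{i\pi/3}\bbZ$. For $r\ge1$,
let $\Lambda_r$ be the hexagon with vertices $\lfloor r\rfloor e^{ik\pi/3}$.
For an edge $e=[x,x']$ we write $e^2=(x'-x)^2$.

A \emph{state} $\alpha$ of a polygon $U$ consists of a set $b(\alpha)$ of
boundary edges, called \emph{occupied}, and a noncrossing pairing of them.
If $|b(\alpha)|$ is odd, one edge is left unpaired. A \emph{field} on $U$ is
a real function $\mu$ on the states of one parity, and is called even or odd
accordingly. Put
\[
\|\mu\|=\max_b\sum_{b(\alpha)=b}|\mu(\alpha)| ,
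\]
and call $\mu$ \emph{neutral} if $\sum_{b(\alpha)=b}\mu(\alpha)=0$ for every
$b$.

Let $\mu_1,\dots,\mu_m$ be fields, at most one of them odd, on disjoint
polygons $U_i$ inside a polygon $V$. Tile the rest of $V$ by lattice
triangles. Choose states $\alpha_i$ on the $U_i$ and even states on the
triangles, agreeing along common edges. Concatenating the pairings and
erasing closed loops gives a state of $V$. With $\iota(\cdot)$ the number of
interior sites, define
\begin{equation}\label{eq:glue}
(\mu_1\otimes\dots\otimes\mu_m)^V(\alpha)
=2^{\sum_i\iota(U_i)-\iota(V)}\sum\prod_i\mu_i(\alpha_i),
\end{equation}
where the sum is over the choices that give $\alpha$. This gluing may be
carried out in stages. We add fields after extending them to a common
polygon, and we write $N_\mu(r)=\|\mu^{\Lambda_r}\|$.

Formula \eqref{eq:glue} is an expectation. Fix $b(\alpha)$, and call an
admissible set of occupied tile edges a \emph{configuration}. Call a site
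\emph{free} if it is interior to $V$ but not to any $U_i$. From one
configuration we obtain every other, exactly once, by choosing a set of free
sites and reversing the status of the edges with just one end in that set.
So \eqref{eq:glue} averages over a uniform configuration, which is generated
by independent fair colors at the free sites. In particular
\begin{equation}\label{eq:norm}
\|(\mu_1\otimes\dots\otimes\mu_m)^V\|\le\prod_i\|\mu_i\|,
\end{equation}
the function $N_\mu$ is nonincreasing, and the glued field is neutral if one
factor is. A \emph{strand} is a maximal path formed by the pairings. A
lattice path is \emph{vacant} if it has no occupied edge. Outside the $U_i$,
the sites along either side of a strand form a vacant path, which we call a
\emph{shore} of the strand.

In this language $t_e$ is an even field on $\Diamond_e$. It gives weight
$1/4$ to the empty state and to a pair of opposite sides, and $-1/4$ to a
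pair of adjacent sides. When all four sides are occupied, it gives $-3/4$ to
the pairing which does not cross $e$, and $1$ to the other pairing. We write
$t$ for $t_{[0,1]}$ extended to $\Lambda_1$. It is neutral, because changing
the color of the origin changes the sign of $\chi_{[0,1]}$.

Now let $\Omega$ have three marked boundary edges $u_1,u_2,u_3$ in
counter-clockwise order. Let $\partial_j$ be the boundary arc between
$u_{j+1}$ and $u_{j+2}$, with indices modulo $3$. Let
$E=\{e_1,\dots,e_n\}$, $n\ge0$, be edges whose closed rhombi are disjoint
and lie in $\Omega$, and let $x_i$ be an endpoint of $e_i$. Tile $\Omega$ by
these rhombi and by triangles, and regard the exterior as occupying
$u_1,u_2,u_3$. Given a tile edge $z$, choose even states on all tiles which
disagree across $z$ and agree across every other edge. A strand then runs
from $z$ to some $u_j$, and we put $H=\tau^j$. Our observable is
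\[
F^E(z)=2^{-\iota(\Omega)}\sum H\prod_it_{e_i}(\alpha_i),
\]
summed over all such choices. For $E=\emptyset$ it is the observable of
\cite{KS}.

If $z$ is a side of a triangular tile, let $\nu_z$ be the following odd
field on that tile. It gives weight $1$ to the three states with one
occupied side and to the state with three occupied sides and $z$ unpaired,
and $0$ to the other states. Then
\begin{equation}\label{eq:Fglue}
F^E(z)=\sum_{j=1}^3\tau^j\,
(t_{e_1}\otimes\dots\otimes t_{e_n}\otimes\nu_z)^\Omega(\alpha^j),
\end{equation}
where $\alpha^j$ occupies $u_1,u_2,u_3$ and leaves $u_j$ unpaired. Every
difference $\nu_z-\nu_{z'}$ is neutral and has norm at most $2$.

Let $\Sigma$ be the triangle with vertices $1,\tau,\tau^2$, and let
$\phi:\Omega\to\Sigma$ be conformal with $\phi(u_j)=\tau^j$. Take a
conformal map $\psi:\Omega\to\bbH$ with $a_j=\psi(u_j)$ finite and
increasing. Let $G_0(a_1,a_2,a_3,\cdot)$ be the conformal map
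$\bbH\to\Sigma$ sending $a_j$ to $\tau^j$, and define $G_n$ from $G_0$ by
\eqref{eq:ward}, now with $a_4\in\bbH$. Writing $w^+=w$ and $w^-=\bar w$,
and $y_i=\psi(x_i)$, set
\begin{multline}\label{eq:fdef}
f^E(z)=\Big(-\frac{\sqrt3}{4\pi}\Big)^n\sum_{\sigma\in\{+,-\}^n}
\prod_i\big(e_i^2\psi'(x_i)^2\big)^{\sigma_i}\\
\times G_n\big(y_1^{\sigma_1},\dots,y_n^{\sigma_n};a_1,a_2,a_3,\psi(z)\big).
\end{multline}
Thus $f^\emptyset=\phi$. Theorem~\ref{thm:ward} will be read off from the
boundary values in the next result.

\begin{theorem}\label{thm:general}
For every $n\ge0$ there exists $c>0$ such that the following holds. Let
$(\Omega,u_1,u_2,u_3,x_1,\dots,x_n)$ be $\eps$-regular of size $R$, and let
$z$ be an edge of $\overline\Omega$ with $|g(z)-g(x_i)|\ge\eps$ for all $i$.
Then
\begin{equation}\label{eq:value}
F^E(z)=f^E(z)+O(R^{-2n-c}).
\end{equation}
If moreover $|g(z)|\le1-\eps$ and $d$ is a unit lattice vector, then
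\begin{equation}\label{eq:gradient}
F^E(z+d)-F^E(z)=d\,(f^E)'(z)+O(R^{-2n-1-c}).
\end{equation}
The constants depend only on $n$ and $\eps$.
\end{theorem}

\begin{remark}\label{rem:cgs}
At the percolation point, the weights in \cite{CGS} for a rhombus of angle
$\theta$ are $1$ for the empty state and for opposite sides,
$\sqrt3/(2\sin\theta)$ for adjacent sides, and
$\sin(\frac{2\pi}3-\theta)/\sin\theta$ and
$\sin(\theta-\frac\pi3)/\sin\theta$ for the two full states. Their
derivative at $\theta=\pi/3$ is $\frac2{\sqrt3}(t_e-\frac14)$. So $t_e$ is
the edge field of \cite{CGS}, centered and multiplied by $\sqrt3/2$.
\end{remark}

\begin{remark}
The percolation results we quote are the Russo--Seymour--Welsh (RSW)
estimate and the two-, four- and six-arm exponents. We have not tried to
optimize $c$.
\end{remark}

We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ when also
$B\lesssim A$. The constants $c,C>0$ may change from line to line, and $R$
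is always assumed to be large.

\section{Preliminaries}

We begin with the exact relations satisfied by $F^E$. Part (i) below is the
argument of \cite{KS}. Part (ii) is an infinitesimal form of the discrete
holomorphicity of the integrable weights, which was observed by Ikhlef and
Cardy \cite{IC}.

\begin{prop}\label{prop:CR}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $z_1,z_2,z_3$ are the sides of a triangular tile in
counter-clockwise order, then $\sum_k\tau^kF^E(z_k)=0$.
\item Let $e\in E$. List the sides $s_1,\dots,s_4$ of $\Diamond_e$
counter-clockwise from an acute corner, and let $d_1,\dots,d_4$ be the
corresponding vectors, so that $s_2=s_4+d_1$. Then
\[
\frac1{2i}\sum_{k=1}^4d_kF^E(s_k)=\frac{\sqrt3}4\,e^2\,
\frac{F^{E\setminus e}(s_2)-F^{E\setminus e}(s_4)}{d_1}.
\]
\item Let $z$ be an edge of $\partial_j$. Then
$F^\emptyset(z)\in[\tau^{j+1},\tau^{j+2}]$, and
$F^E(z)\in\bbR(\tau^{j+1}-\tau^{j+2})$ if $E\neq\emptyset$.
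\end{enumerate}
\end{prop}

\begin{proof}
For (i) and (ii), fix the states of all other tiles. They occupy a set $b$
of one or three sides of the given tile. If side number $k$ is in $b$, let
$h_k$ be the value of $H$ when that side is unpaired and the remaining sides
in $b$ are paired. If $|b|=3$ and the three strands lead to $u_1,u_2,u_3$,
then by planarity the $h_k$, in counter-clockwise order, are proportional to
$(\tau^2,1,\tau)$. Otherwise exactly one strand leads to a marked edge, and
the $h_k$ are equal. Since $\sum_k\tau^k=\sum_k\tau^{2k}=0$, this proves
(i).

For (ii), rotate so that $d_1=1$ and $d_2=e^{i\pi/3}$. Then $e^2=-d_2$, and
the claim is
\[
\sum_kd_kF^E(s_k)=-\tfrac{i\sqrt3}2\,d_2
\big(F^{E\setminus e}(s_2)-F^{E\setminus e}(s_4)\big).
\]
If $|b|=1$, opposite sides receive equal contributions and both members
vanish. Up to rotation by $\pi$ there are two cases with $|b|=3$. Their
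contributions are as follows.
\[
\begin{array}{c|cccc|cc}
&\multicolumn{4}{c|}{F^E}&\multicolumn{2}{c}{F^{E\setminus e}}\\
b&s_1&s_2&s_3&s_4&s_2&s_4\\ \hline
s_2,s_3,s_4&h_2-\frac34h_4&-\frac14h_2&\frac14h_3&-\frac14h_4&h_2&h_4\\[2pt]
s_3,s_4,s_1&-\frac14h_1&h_1-\frac34h_3&-\frac14h_3&\frac14h_4&h_3&h_4
\end{array}
\]
If the $h_k$ are equal, both members vanish. If they are $(\tau^2,1,\tau)$
in the listed order, both members equal $-\frac32d_2$ in the first row and
$-\frac32$ in the second.

In (iii), planarity forces $H\in\{\tau^{j+1},\tau^{j+2}\}$. The weights are
real, and their sum is $1$ if $E=\emptyset$ and $0$ otherwise.
\end{proof}

The function $f^E$ solves the corresponding continuum problem.

\begin{lemma}\label{lem:continuum}
If $E\ne\emptyset$, then $f^E$ is holomorphic in $\Omega$ apart from at most
simple poles at the $x_i$, with residues
$\frac{\sqrt3}{4\pi}e_i^2(f^{E\setminus e_i})'(x_i)$. It is continuous up to
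the boundary, vanishes at $u_1,u_2,u_3$, and takes values in
$\bbR(\tau^{j+1}-\tau^{j+2})$ between $u_{j+1}$ and $u_{j+2}$.
\end{lemma}

\begin{proof}
We first recall why $G_n$ is symmetric in the $y_i$. For a function $v$, let
\[
L_v=\sum_{l\ge3}\big(v(y_l)\partial_{y_l}+2v'(y_l)\big)
+\sum_kv(a_k)\partial_{a_k},
\]
so that $[L_p,L_q]=L_{pq'-qp'}$. Take $p(\zeta)=1/(y_1-\zeta)$,
$q(\zeta)=1/(y_2-\zeta)$ and $y=y_1-y_2$. Then
$G_n=(L_pL_q+L_{2q/y^2-q^2/y})G_{n-2}$. Subtracting the same expression with
$y_1$ and $y_2$ exchanged leaves $L_vG_{n-2}$, where
\[
v=pq(q-p)+2(q-p)/y^2-(p^2+q^2)/y .
\]
This vanishes because $q-p=ypq$. Symmetry follows by induction.

In \eqref{eq:ward}, the only term singular at $a_4=y_1$ is
$(y_1-a_4)^{-1}\partial_{a_4}G_{n-1}$. With symmetry and \eqref{eq:fdef},
this gives the poles and residues. By the Schwarz--Christoffel formula,
$G_0-\tau^j$ is $(a_4-a_j)^{1/3}$ times a holomorphic function of $a$ near
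$a_4=a_j$, and $G_0$ is holomorphic at all other real $a_4$ and at infinity.
The operator in \eqref{eq:ward} kills constants and preserves these forms,
which gives continuity and the zeros. Finally, on the arc in question $G_0$
is $\tau^{j+1}$ plus a real function times $\tau^{j+1}-\tau^{j+2}$. The sum
\eqref{eq:fdef} applies to $G_0$ a differential operator which kills
constants and has real coefficients for real $a_4$.
\end{proof}

\subsection{Percolation estimates}

Smirnov and Werner \cite{SW} showed that for even $k$, the probability of
$k$ arms of alternating colors across $\Lambda_R\setminus\Lambda_r$ is
$O((r/R)^{a})$ for every $a<(k^2-1)/12$. Around an odd field the colors are
not globally defined, and we need the following variant.

\begin{lemma}\label{lem:arms}
Take a uniform configuration on $\Lambda_R\setminus\Lambda_r$ with a
prescribed set $b$ of occupied edges on $\partial\Lambda_R$, and let $Z$ be
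the number of strands crossing the annulus. If $|b|$ is even, then
$Z\ge6$ has probability $O((r/R)^{5/2})$. If $|b|$ is odd, then $Z\ge3$ and
$Z\ge5$ have probabilities $O((r/R)^{1/5})$ and $O((r/R)^{6/5})$.
\end{lemma}

\begin{proof}
The restriction to $\Lambda_{R-1}\setminus\Lambda_r$ is uniform among all
configurations of the given parity, and the two parity classes have the same
size. The even class consists of ordinary percolation interfaces, where $k$
crossing strands give $k$ alternating arms. So it suffices to inject the odd
configurations with $Z\ge k+1$ into the even ones with $Z\ge k$. We do this
as in \cite{KS}.

Inspect the inner boundary edges in a fixed order, following each strand
found, until $k$ crossing strands have been seen. If there is one more, then
some chain of unvisited triangles leads from an uninspected inner edge to an
outer edge. Take the first such chain in a fixed order, and reverse the
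status of the edges it passes through. The parity changes and the
exploration does not, so the map is injective.
\end{proof}

Let $\mu$ be a neutral field on $\Lambda_r$. Define $M_\mu(r)$ as the
supremum of
\[
\|\mu\|_{\Omega,b}=\sum_{b(\alpha)=b}|\mu^\Omega(\alpha)|
\]
over polygons $\Omega\supset\Lambda_r$ and sets $b$ of edges of
$\partial\Omega\cap\partial\Lambda_r$, with $|b|=3$ if $\mu$ is odd and
$|b|=4$ if $\mu$ is even. These polygons have
$\dist(0,\partial\Omega)\asymp r$, and for them we take $g(0)=0$. They
control all other boundary conditions.

\begin{prop}\label{prop:reduce}
Let $\mu$ be a neutral field on $\Lambda_r$, and let $R\ge r$. Then
\begin{equation}\label{eq:reduce}
N_\mu(R)\le M_\mu(r)+C(r/R)^aN_\mu(r),
\end{equation}
where $a=6/5$ if $\mu$ is odd and $a=5/2$ if $\mu$ is even. If $\mu$ is odd,
then also
\begin{equation}\label{eq:odd}
N_\mu(R)\le C(r/R)^{1/5}N_\mu(r).
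\end{equation}
\end{prop}

\begin{proof}
Fix the occupied edges of $\partial\Lambda_R$, and peel the polygon as
follows. While some occupied boundary edge is not on $\partial\Lambda_r$,
reveal and remove the triangle adjacent to it. If the remainder splits,
reveal and remove the piece which does not contain $\Lambda_r$. At each
stage we have a polygon containing $\Lambda_r$, and each of its occupied
boundary edges is joined to $\partial\Lambda_R$ by a revealed strand.

We end with a polygon $\Omega$ and a set $b$ of $Z$ occupied edges, all on
$\partial\Lambda_r$. Given what has been revealed, the configuration in
$\Omega$ is uniform, and the state of $\Lambda_R$ is a function of the state
of $\Omega$. It therefore suffices to bound $\bbE\|\mu\|_{\Omega,b}$. If
$Z\le2$, only one state occupies $b$, and its weight is zero by neutrality.
If $Z\in\{3,4\}$, then $\|\mu\|_{\Omega,b}\le M_\mu(r)$. In all cases
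$\|\mu\|_{\Omega,b}\le N_\mu(r)$. Now apply Lemma~\ref{lem:arms}.
\end{proof}

Let $g:\Omega\to\bbD$ be conformal, with
$R=\dist(g^{-1}(0),\partial\Omega)$. The Beurling and Koebe estimates
\cite[Chapter~3]{Lawler} give, for every curve $\gamma$ in
$\overline\Omega$,
\begin{equation}\label{eq:beurling}
\diam g(\gamma)\lesssim(\diam\gamma/R)^{1/2}.
\end{equation}
For $w\in\partial\bbD$, let
$A(w;r,r')=\{z\in\Omega:r<|g(z)-w|<r'\}$. We need the RSW estimate in these
coordinates. The argument is standard; compare \cite{KeS}.

\begin{lemma}\label{lem:rsw}
Color the interior sites of $\Omega$ by independent fair coins. If
$R^{-1/2}\le r<r'\le1/2$, then a monochromatic path of interior sites
crosses $A(w;r,r')$ with probability at most $C(r/r')^c$.
\end{lemma}

\begin{proof}
By \eqref{eq:beurling} we may assume that the $g$-image of every edge has
diameter at most $r/10$. By independence, it then suffices to bound the
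probability by $1/2$ when $r'=Lr$, for one large constant $L$.

The crosscuts of $A(w;r,Lr)$ which separate its two ends form a family of
extremal length at most $\pi/\log L$. Let $D$ be the infimum of their
diameters, so that $D\gtrsim1$ by \eqref{eq:beurling}. Choose one of
diameter at most $2D$ and a point $x$ on it. Every crossing meets the closed
disk of radius $2D$ about $x$. If some crossing lies in the disk $B(x,mD)$,
then every crosscut has length at least $D$ inside $B(x,(m+1)D)$. This gives
$1/(\pi(m+1)^2)\le\pi/\log L$. So for $m$ fixed and $L$ large, every
crossing leaves $B(x,mD)$, and RSW applies.
\end{proof}

Suppose that a field has been inserted, and that $A(w;r,r')$ avoids the
polygons $U_i$. This region is simply connected, so each lattice cycle in it
has an even number of occupied edges. After a deterministic change of
colors, the vacant paths in the region are therefore the monochromatic ones.
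Hence Lemma~\ref{lem:rsw} also bounds vacant crossings by interior sites.
Conditionally on an exploration, it bounds vacant crossings by unexplored
interior sites. The same holds in any polygon contained in $\Omega$.

\begin{corollary}\label{cor:close}
Let $\mu$ be a neutral field on $\Lambda_{R/4}$, and let $(\Omega,b)$ be as
in the definition of $M_\mu(R)$. If two edges of $b$ have $g$-images within
distance $\eps\ge R^{-1/2}$, then
$\|\mu\|_{\Omega,b}\le C\eps^cN_\mu(R/4)$, with absolute constants.
\end{corollary}

\begin{proof}
By neutrality, a configuration contributes only if all strands from $b$
reach $\Lambda_{R/4}$. One of the arcs between consecutive edges of $b$ has
a $g$-image of diameter $O(\eps)$. A shore joins this arc to
$\Lambda_{R/4}$, and the strands separate that shore from the other arcs. So
a vacant path of interior sites crosses some fixed $A(w;C\eps,1/2)$. This
region avoids $\Lambda_{R/4}$ by the Schwarz lemma.
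\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Background and set-up}

Take the data of Theorem~\ref{thm:general}. Implied constants may now depend
on $n$ and $\eps$, but exponents do not depend on $\eps$. Put
\[
K(R)=1+\sup_{1\le r\le R}r^2N_t(r),\qquad \mathcal A=\big(K(R)R^{-2}\big)^n .
\]
We do not yet know that $K$ is bounded.

By Proposition~\ref{prop:CR}(i), the three values of $F^E$ on a triangular
tile are those of a complex affine function. We extend $F^E$ to the tile by
this function, and to each rhombus by the constant $F^E(s_1)$. The extension
may jump across edges. Between two triangular tiles, the jump is affine and
vanishes at the midpoint.

Following \cite{MNW}, we pass to the triangle $\Sigma$ and reflect. Let
$\mathcal G$ be the group generated by the reflections in its sides. Extend
a function $J$ on $\Sigma$ to $\bbC$ by $J(\gamma w)=\gamma_0(J(w))$, where
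$\gamma_0$ is the real-linear part of $\gamma\in\mathcal G$. The result is
periodic under the lattice $\mathcal L$ of translations in $\mathcal G$. Let
$w_i=\phi(x_i)$, and let $\mathcal P$ be the union of their orbits.

By regularity, $\phi\circ g^{-1}$ is $\frac13$-H\"older with Lipschitz
inverse, and $|\phi'(x_i)|\asymp1/R$. Choose $\rho\asymp1$ so that the disks
$B(w_i,4\rho)$ are disjoint, lie in $\Sigma$, and correspond to points with
$|g-g(x_i)|<\eps/4$. For $n\ge1$, Lemma~\ref{lem:continuum} shows that the
extension of $f^E\circ\phi^{-1}$ is an elliptic function which vanishes at
$1$ and has at most simple poles, all in $\mathcal P$. Its residue at $w_i$
is
\[
\tfrac{\sqrt3}{4\pi}\,e_i^2\,\phi'(x_i)^2\,
(f^{E\setminus e_i}\circ\phi^{-1})'(w_i).
\]
By induction on $n$, the function $f^E\circ\phi^{-1}$ and each of its
derivatives are $O(R^{-2n})$ on $\Sigma$ at distance $\gtrsim1$ from
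$\mathcal P$.

Let $J$ be the extension of $(F^E-f^E)\circ\phi^{-1}$. Let
$\eta=R^{-c_1}$, where $c_1>0$ is a small absolute constant. Fix a smooth
radial function $h$ of integral $1$ supported in $\bbD$, and put
$h_\eta=\eta^{-2}h(\cdot/\eta)$ and $Q=J*h_\eta$. Then $Q$ has the same
symmetries as $J$. The rotation of order three about $1$ shows that
$Q(1)=0$. Finally, with the notation of Proposition~\ref{prop:CR}(ii) for
the rhombus of $e_i$, put
\[
\mathcal D_i=\frac{F^{E\setminus e_i}(s_2)-F^{E\setminus e_i}(s_4)}{d_1}
-(f^{E\setminus e_i})'(x_i).
\]

\subsection{Proof of Theorems~\ref{thm:general} and \ref{thm:ward}}

We use three estimates, whose proofs occupy Section~\ref{sec:errors}. In the
third, $\theta_v$ is translation by a lattice vector $v$, and
$\nabla_v\mu=\theta_v\mu-\mu$.

\begin{lemma}\label{lem:holder}
If $\dist(w,\mathcal P)\ge\rho$, then the oscillation of $J$ on $B(w,\eta)$
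is $O(\eta^c\mathcal A)$.
\end{lemma}

\begin{lemma}\label{lem:dbar}
If $w\in\Sigma$ and $\dist(w,\partial\Sigma)\ge2\eta$, then
\[
\dbar Q(w)=\frac{\sqrt3}4\sum_ie_i^2\,\mathcal D_i\,\phi'(x_i)\,
h_\eta(w-w_i)+O(\eta\mathcal A).
\]
\end{lemma}

\begin{lemma}\label{lem:smooth}
There exist an integer $k\ge2$ and $\beta\in(1,2)$ with the following
property. Let $\nu=\nu_z$ be placed on a triangle of $\Lambda_1$, let $d$ be
a unit lattice vector, and let $s\ge1$ be an integer. Then
$N_{\nabla_{sd}^k\nu}(R)\le C(s/R)^\beta$ for all $R\ge(k+1)s$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Step 1: the Cauchy formula.} Let $\zeta$ be the Weierstrass zeta
function of $\mathcal L$, and let $\Pi$ be a period parallelogram. For
$w\in\overline\Sigma$, the function $\zeta(u-w)-\zeta(u-1)$ is elliptic in
$u$. Its modulus is at most
$C/\dist(u,w+\mathcal L)+C/\dist(u,1+\mathcal L)$. Stokes' theorem on the
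torus gives
\[
Q(w)=Q(w)-Q(1)
=-\frac1\pi\int_\Pi\dbar Q(u)\big(\zeta(u-w)-\zeta(u-1)\big)\,dA(u).
\]
Let $\dist(w,\mathcal P)\ge2\rho$. Within $2\eta$ of the reflection lines,
Lemma~\ref{lem:holder} gives $|\dbar Q|\lesssim\eta^{c-1}\mathcal A$. The
modulus of the kernel has integral $O(\eta\log(1/\eta))$ over this region.
Elsewhere we use Lemma~\ref{lem:dbar} and symmetry. Since also
$|Q(w)-J(w)|\lesssim\eta^c\mathcal A$, we obtain
\begin{equation}\label{eq:cauchy}
|F^E(z)-f^E(z)|\lesssim K(R)^nR^{-2n-c}+R^{-1}\sum_i|\mathcal D_i|
\end{equation}
for all $z$ as in \eqref{eq:value}. This proves \eqref{eq:value} for $n=0$.

\emph{Step 2: from values to derivatives.} Suppose that \eqref{eq:value}
holds for some $n$ and every $\eps$, and that either $n=0$ or $K$ is
bounded. We deduce \eqref{eq:gradient} by the proof of Marchaud's
inequality. Let $c<1$ be the exponent in \eqref{eq:value}, and let
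$S\asymp R^{1-c/2}$ be a power of $2$. For integers $0\le m\le k^2S$, put
$u(m)=(F^E-f^E)(z+md)$, and write $\nabla_su(m)=u(m+s)-u(m)$.

In \eqref{eq:Fglue}, extend the fields $t_{e_i}$ and
$\nabla^k_{sd}\nu_{z+md}$ to disjoint hexagons of radius $\asymp R$. By
\eqref{eq:norm}, Lemma~\ref{lem:smooth} and the smoothness of $f^E$, we have
$|\nabla_s^ku|\lesssim R^{-2n}(s/R)^\beta$ for $s\le S$. With
$B=R^{-2n-c\beta/2}$, this gives
\[
|u|\lesssim B,\qquad|\nabla_s^ku|\lesssim B(s/S)^\beta .
\]
For $1\le j\le k$, let $\omega_j(s)$ be the maximum of $|\nabla_s^ju(m)|$
over $0\le m\le\binom j2S$. The identity
$\nabla_{2s}^j=\nabla_s^j(2+\nabla_s)^j$ shows that, for $j<k$ and
$s\le S/2$,
\[
\omega_j(s)\le2^{-j}\omega_j(2s)+C\omega_{j+1}(s).
\]
Also $\omega_j(S)\lesssim B$. Since $\beta<2$, downward induction gives
$\omega_j(s)\lesssim B(s/S)^\beta$ for $j\ge2$ and dyadic $s$. Since
$\beta>1$, the case $j=1$ gives
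\[
|u(1)-u(0)|\lesssim B/S\asymp R^{-2n-1-c(\beta-1)/2}.
\]
This implies \eqref{eq:gradient}. In particular, the theorem holds for
$n=0$.

\emph{Step 3: $K$ is bounded.} Let $(\Omega,b)$, with
$b=\{u_1,\dots,u_4\}$, be as in the definition of $M_t(R)$, and let
$E=\{[0,1]\}$. The two states occupying $b$ have opposite weights, so
$\|t\|_{\Omega,b}=\frac2{\sqrt3}|F^E(u_4)|$. If the points $g(u_j)$ are
$\eps$ apart, we apply \eqref{eq:cauchy}, where
$\mathcal D_1=O(R^{-1-c})$ by the case $n=0$. Otherwise we apply
Corollary~\ref{cor:close}. Thus
\[
R^2M_t(R)\le C_\eps+\big(C_\eps R^{-c}+C\eps^c\big)K(R),
\]
where $C$ does not depend on $\eps$. By \eqref{eq:reduce}, for $L\ge1$,
\[
(LR)^2N_t(LR)\le C_\eps L^2+
\big(C_\eps L^2R^{-c}+CL^2\eps^c+CL^{-1/2}\big)K(R).
\]
Choose $L$ large and then $\eps$ small. For all large $R$, the coefficient
of $K(R)$ is at most $1/2$. Hence $K(LR)\le C'+K(R)/2\le C'+K(LR)/2$, and so
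\begin{equation}\label{eq:dimension}
N_t(R)\le CR^{-2}\qquad\text{for all }R\ge1 .
\end{equation}

\emph{Step 4: induction on $n$.} If the theorem holds for $n-1$, then
$\mathcal D_i=O(R^{-2n+1-c})$ by \eqref{eq:gradient}, applied with $\eps/2$.
Now \eqref{eq:cauchy} and \eqref{eq:dimension} give \eqref{eq:value} for
$n$, and Step~2 gives \eqref{eq:gradient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ward}]
Take $z=u_4$. The configurations counted by $F^E(u_4)$ are the interfaces of
the colorings in \eqref{eq:tdef}. The yellow crossing occurs exactly when
$u_4$ is paired with $u_1$, and otherwise $u_4$ is paired with $u_3$. So
$H=1+(\tau-1)X$, and for $n\ge1$,
\[
F^E(u_4)=(\tau-1)\langle t_{e_1}\cdots t_{e_n}X\rangle .
\]
The Schwarz--Christoffel formula gives $G_0=1+(\tau-1)W_0$ for $a_4>a_3$,
and hence $G_n=(\tau-1)W_n$. Apply \eqref{eq:value} with
$e_i=[x_i,x_i+\tau^{k_i}]$, multiply by
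$\prod_i(-\frac{4\pi}{3\sqrt3}\tau^{k_i})$, and sum over the $k_i$. Since
$\sum_k\tau^k\tau^{2k}=3$ and $\sum_k\tau^k\tau^{-2k}=0$, only the term
$\sigma=(+,\dots,+)$ of \eqref{eq:fdef} survives, and the numerical factors
cancel.
\end{proof}

\section{Bounding the error terms}\label{sec:errors}

\subsection{The error integral}

Let $U_i\subset\phi^{-1}(B(w_i,\rho/4))$ be a hexagon of radius $\asymp R$
centered at $x_i$. When each $t_{e_i}$ is extended to $U_i$, the product of
the norms is $O(\mathcal A)$. Suppose that $B(z,D)$ lies in $\Omega$ and
avoids the $U_i$. Applying \eqref{eq:odd} to $\nu_z-\nu_{z'}$, we get
\begin{equation}\label{eq:interior}
|F^E(z)-F^E(z')|\lesssim\big(|z-z'|/D\big)^{1/5}\mathcal A
\end{equation}
for edges $z,z'$ with $|z-z'|\le D/4$.

\begin{proof}[Proof of Lemma~\ref{lem:holder}]
We first show that for $\xi\in\partial\bbD$ and $r\asymp\sqrt\eta$,
\begin{equation}\label{eq:boundary}
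|F^E(z)-F^E(z')|\lesssim r^c\mathcal A
\qquad\text{if }g(z),g(z')\in B(\xi,r).
\end{equation}
Join the edges $z$ and $z'$ by a chain of triangles whose $g$-image lies in
$B(\xi,2r)$. Reversing occupation along the chain is a bijection between the
choices counted by $F^E(z)$ and by $F^E(z')$. It does not affect the states
of the $U_i$. If the strand from some $u_j$ avoids the closed triangles of
the chain, then it ends at another marked edge, and $H$ is unchanged.

Suppose instead that all three strands meet the chain. One arc, say
$\partial_3$, has a $g$-image disjoint from $B(\xi,\eps/3)$. Stop the
strands from $u_1$ and $u_2$ when they meet the chain, and join them through
it. The resulting crosscut separates $\partial_3$ from
$\partial_1\cup\partial_2$. The shore of the first strand on the side of
$\partial_3$ therefore contains a crossing of $A(\xi;3r,\eps/4)$ by interior
sites. The existence of such a vacant crossing does not depend on the states
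of the $U_i$, and it has probability $O(r^c)$ by Lemma~\ref{lem:rsw}. This
proves \eqref{eq:boundary}.

By symmetry we may take $w\in\overline\Sigma$. The contribution of $f^E$ to
the oscillation is controlled by its derivative bound. If
$\dist(w,\partial\Sigma)\ge\sqrt\eta$, we use \eqref{eq:interior}. Indeed,
Koebe's theorem shows that $\phi^{-1}(B(w,\sqrt\eta))$ contains a disk about
$\phi^{-1}(w)$ of some radius $D\gtrsim R\eta^C\ge1/\eta$, while
$\phi^{-1}(B(w,\eta))$ has diameter $O(\sqrt\eta D)$.

Otherwise \eqref{eq:boundary} shows that on $\Sigma\cap B(w,2\sqrt\eta)$ the
function $J$ is within $O(\eta^c\mathcal A)$ of a constant. Consider a side
of $\Sigma$ which meets $B(w,\eta)$. By Proposition~\ref{prop:CR}(iii) and
Lemma~\ref{lem:continuum}, the constant is within $O(\eta^c\mathcal A)$ of
the line through $0$ parallel to that side. The linear part of the
corresponding reflection fixes this line. So the bound persists for the
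extended function.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dbar}]
Put $p(z)=h_\eta(w-\phi(z))\phi'(z)$. A change of variables gives
\[
\dbar Q(w)=-\int_\Omega(F^E-f^E)\,\dbar p\,dA .
\]
By \eqref{eq:beurling} and Koebe's theorem, the support of $p$ has distance
$\gtrsim R\eta^C$ from $\partial\Omega$ and diameter $O(R\eta^{-C})$. By
Cauchy's estimates for the bounded function $\phi$, the Lipschitz constant
of $p$ is $O(\eta^{-C}R^{-2})$.

Lemma~\ref{lem:continuum} gives
\[
-\int_\Omega f^E\,\dbar p\,dA
=\frac{\sqrt3}4\sum_ie_i^2(f^{E\setminus e_i})'(x_i)\,p(x_i).
\]
On each tile, $2i\int F^E\dbar p\,dA=\oint F^Ep\,dz$. Summing over the tiles
leaves the integrals of the jumps of $F^E$ against $p$. Between two
triangles the jump has mean zero, so only the variation of $p$ along the
edge contributes. Around $\Diamond_{e_i}$ the jump integrates to
$-\sum_kd_kF^E(s_k)$, which is given by Proposition~\ref{prop:CR}(ii). We
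obtain the main term of the lemma, with an error
\begin{equation}\label{eq:error}
O\Big(\eta^{-C}R^{-2}\sum_\Delta\osc_\Delta F^E\Big).
\end{equation}
The sum is over the triangular tiles within a bounded distance of the
support of $p$. The jumps around a rhombus are bounded by the oscillations
on the ring of triangles surrounding it.

Let $\Delta$ be at distance $r$ from $x_i$, where $10\le r\le c'R$ and $c'$
is small, and let $z,z'$ be two of its sides. Extend $t_{e_i}$ to the
hexagon of radius $r/4$, where its norm is $O(K(R)r^{-2})$. Glue it to
$\nu_z-\nu_{z'}$ in the hexagon of radius $2r$. By \eqref{eq:odd}, applied
in a hexagon of radius $r/4$ about $\Delta$, the result has norm
$O(K(R)r^{-2-1/5})$. It is again odd and neutral, so extending it to $U_i$
gains another factor $O((r/R)^{1/5})$. Hence
\[
\osc_\Delta F^E\lesssim R^{-1/5}(R/r)^2\mathcal A .
\]
For triangles closer to $x_i$, the last extension alone gives this bound
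with $r=10$. For every remaining triangle, \eqref{eq:interior} with smaller
hexagons $U_i$ gives
$\osc_\Delta F^E\lesssim\eta^{-C}R^{-1/5}\mathcal A$. So \eqref{eq:error} is
$O(\eta^{-C}R^{-1/5}\mathcal A\log R)$. This is $O(\eta\mathcal A)$ if $c_1$
is small enough.
\end{proof}

\subsection{Shifted domains}

As in \cite{MNW}, we regard a translation of the field as a translation of
the domain. The bound below is proportional to the norm of the field, which
allows it to be iterated. Its proof moves one boundary arc at a time, in the
manner of the continuity lemma for crossing events in \cite{SS}. All
constants in this subsection are absolute.

\begin{lemma}\label{lem:shift}
There exists $c_0>0$ such that, if $\mu$ is an odd neutral field on
$\Lambda_r$ and $v$ is a nonzero lattice vector, with $r,|v|\le R/10$, then
\[
M_{\nabla_v\mu}(R)\lesssim\big((|v|/R)^{c_0}+(r/R)^{6/5}\big)N_\mu(r).
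\]
\end{lemma}

\begin{proof}
Take $(\Omega,u_1,u_2,u_3)$ as in the definition of $M_{\nabla_v\mu}(R)$. In
this proof $\eta=(|v|/R)^{1/3}$, which we may assume to be small. By
\eqref{eq:beurling}, curves of diameter $O(|v|)$ have $g$-images of diameter
$o(\eta)$. By Corollary~\ref{cor:close}, applied to $\mu$ and to
$\theta_v\mu$, we may assume that the points $g(u_j)$ are $100\eta$ apart.
For a polygon $D$ with three marked edges, we regard $\mu^D$ as the vector
of the weights of $\alpha^1,\alpha^2,\alpha^3$.

\emph{Step 1: reduction to one arc.} Let $\lambda$ be a lattice crosscut of
$D$ from a site of $\partial_2$ to a site of $\partial_1$, and let
$\lambda^\circ$ be the set of its other sites. To \emph{push} $\partial_3$
to $\lambda$ is to replace $D$ by the component $D'$ of $D\setminus\lambda$
adjacent to $u_3$. The first and last edges of $\lambda$ become the new
marks $u_1'$ and $u_2'$. The other arcs are pushed likewise, with indices
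permuted cyclically.

Follow the curve $\{|g|=1-\eta\}$ by a lattice path and erase the small
loops. This gives a polygon $\Omega_*$. The $g$-images of
$\partial\Omega_*$ and $\partial\Omega_*+v$ are within $o(\eta)$ of the
circle of radius $1-\eta$, as parametrized curves. Take three radii of
$\bbD$ ending at distance $10\eta$ from $g(u_1),g(u_2),g(u_3)$, on the
images of $\partial_2,\partial_1,\partial_2$ respectively. Follow their
preimages by simple lattice paths $\ell_j$, from the last site $p_j$ in
$\overline\Omega_*$ to the first site on $\partial\Omega$. Write
$[p_i,p_j]$ for counter-clockwise arcs of $\partial\Omega_*$.

Push $\partial_3$ to $\ell_1\cup[p_1,p_2]\cup\ell_2$, then $\partial_1$ to
$[p_2,p_3]\cup\ell_3$, and then $\partial_2$ to $[p_3,p_1]$. We arrive at
$\Omega_*$, with marks determined by the $p_j$. Three similar pushes lead
from $\Omega$ to $\Omega_*+v$, with the translated marks. For these we
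follow $\ell_j+v$ until $|g|$ reaches $1-\eta/2$, and then continue along a
radius.

Since $\mu^{\Omega_*}=(\theta_v\mu)^{\Omega_*+v}$, it suffices to show that
each push satisfies
\begin{equation}\label{eq:push}
|\mu^D-\mu^{D'}|\lesssim\big(\eta^c+(r/R)^{6/5}\big)N_\mu(r),
\end{equation}
and the same for $\theta_v\mu$. We treat a push of $\partial_3$ and the
field $\mu$, with $U=\Lambda_r$ and $V=\Lambda_{R/10}$. For $\theta_v\mu$,
translate $U$ and $V$.

We use two features of the construction. First, at every stage the $g$-image
of each arc lies within $O(\eta)$ of that of the corresponding arc of
$\Omega$. Second, each $y\in\lambda^\circ$ is joined to $\partial_3$ by a
crosscut $\sigma_y$ of the removed piece $D\setminus\overline{D'}$ with
$\diam g(\sigma_y)=O(\eta)$. Indeed, the image of the boundary of that piece
follows the boundary of an annular sector of width $\eta$ within $o(\eta)$.
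Near an end of the sector, let $\sigma_y$ run alongside this boundary.
Elsewhere, follow a radius inward until just before it meets $\lambda$, and
then run alongside $\lambda$. Let $w_y=g(y)/|g(y)|$.

\emph{Step 2: the coupling.} Fix a chain $\kappa$ of triangles in
$D'\setminus U$ from $u_3$ to an edge of $\partial U$. Color
$\partial_1\cup\partial_2$ yellow, $\partial_3$ blue, and the free sites at
random. Occupy the edges whose ends have different colors, and then reverse
the edges through which $\kappa$ passes. This gives the uniform
configuration in $D$. Recoloring $\lambda^\circ$ blue gives the uniform
configuration in $D'$.

Call a configuration \emph{full} if the strands from all three marks reach
$U$. Other configurations contribute zero, by neutrality. By
Lemma~\ref{lem:arms}, at a cost $O((r/R)^{6/5})$ in probability we may
suppose that at most three strands cross $V\setminus U$. The contribution of
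a full configuration is then determined by its restriction to $V$ and by the
endpoint of the strand from $u_3$.

Explore the strand from $u_3$, revealing the opposite vertex of each
triangle it enters. Stop when it reaches $U$, or when that vertex is some
$y\in\lambda^\circ$. The explored path $\gamma$ is the same in both
configurations.

\emph{Step 3: $\gamma$ stops at $y$.} Extended to $y$, the path $\gamma$ is
a crosscut of $D'$ which separates $u_1'$ from $u_2'$ and avoids $U$. So the
configuration in $D'$ is not full. Extended further by $\sigma_y$, it is a
crosscut of $D$ separating $\partial_1$ from $\partial_2$. Suppose that $U$
is on the side of $\partial_2$; the other case is symmetric.

If the configuration in $D$ is full, its three strands divide
$D\setminus U$ into three sectors, and a vacant path $P$ joins $\partial_1$
to $U$ within one of them. The boundary sites in this sector belong to
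$\partial_1$. The explored sites in it belong to the shore of $\gamma$
attached to $\partial_1$. All these sites are on the side of the crosscut
opposite to $U$. Now $P$ cannot cross $\gamma$, so it meets $\sigma_y$, and
after the last meeting it uses only unexplored interior sites. It crosses
$A(w_y;C\eta,1/2)$. By Lemma~\ref{lem:rsw}, this has conditional probability
$O(\eta^c)$.

\emph{Step 4: $\gamma$ reaches $U$.} If both configurations are full, or
neither is, their contributions agree. To describe the other cases, replace
$\kappa$ by $\gamma$. This reverses the colors on a set of sites disjoint
from $\partial D\cup\lambda$. In the new colors, a path is vacant if and
only if it is monochromatic and does not cross $\gamma$.

Suppose that the configuration in $D$ is full. Then a blue vacant path joins
$\partial_3$ to $U$. Its part after the last visit to $\lambda^\circ$ is
vacant in $D'$, and with $U$ and $\gamma$ it separates $u_1'$ from $u_2'$.
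So the configuration in $D'$ is full too.

It remains to bound the probability that the configuration in $D'$ is full,
while a strand joins $u_1$ to $u_2$ in $D$. The yellow shore $P$ of this
strand runs from $\partial_2$ to $\partial_1$. In $D'$, follow the strand
from $U$ to $u_1'$ until it first enters a triangle whose opposite vertex
$y$ is in $\lambda^\circ$, and call this part $\gamma'$. It is present in
both configurations.

Join $\gamma$ to $\gamma'$ through $U$, and continue to $y$ and along
$\sigma_y$. This crosscut of $D$ separates $\partial_2$ from $\partial_1$,
and $P$ can meet it only in $\sigma_y$. The yellow shore of $\gamma'$ is on
the side of $\partial_2$. To see this, note that it is so when $\gamma'$ is
continued to $u_1'$ instead, and that $\partial_2$ lies on the same hand of
both curves as they leave $u_3$. Consequently, from its last meeting with
$\sigma_y$ until it reaches $\partial_1$, the path $P$ uses only interior
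sites which are not on the shores of $\gamma'$.

If $\dist(g(y),g(\partial_1))\ge\sqrt\eta$, this part of $P$ crosses
$A(w_y;C\eta,\sqrt\eta/2)$. To bound the probability of this, we do not
explore $\gamma$. We reveal the configuration in $V$, choose one of the at
most three strands crossing $V\setminus U$, and explore it from $U$ until it
first meets a vertex $y\in\lambda^\circ$ as above. By Lemma~\ref{lem:rsw}, a
vacant crossing by unexplored interior sites then has conditional
probability $O(\eta^c)$. We sum over the three choices.

If $\dist(g(y),g(\partial_1))<\sqrt\eta$, then $g(y)$ is within
$O(\sqrt\eta)$ of the images of two different arcs of $\Omega$, and so of
the image $\xi$ of one of the three original marks. The blue shore of
$\gamma'$ consists of interior sites and crosses $A(\xi;C\sqrt\eta,1/2)$.
This too has probability $O(\eta^c)$.

Each configuration contributes a vector of size at most $N_\mu(r)$, so
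\eqref{eq:push} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
The fields $\mu_j=\nabla_{sd}^{j+1}\nu$, $j\ge0$, are odd and neutral. Let
$q=\min(5c_0/6,1/2)$, and define $\beta_0=0$ and
$\beta_{j+1}=\beta_j+q(6/5-\beta_j)$. We show by induction that
\[
N_{\mu_j}(R)\le C_j(s/R)^{\beta_j}\qquad\text{for }R\ge(j+2)s.
\]
Since $\|\mu_j\|\le2^{j+1}$, this is clear when $j=0$ or when $R/s$ is
bounded. For $R/s$ large, apply Lemma~\ref{lem:shift} to $\mu_j$ with
$r=R(s/R)^q$. We get
\[
M_{\mu_{j+1}}(R)\le CC_j(r/R)^{6/5}(s/r)^{\beta_j}
=CC_j(s/R)^{\beta_{j+1}}.
\]
As $\beta_{j+1}<6/5$, inequality \eqref{eq:reduce} gives, for a large $L$
depending only on $j$,
\[
N_{\mu_{j+1}}(LR)\le CC_j(s/R)^{\beta_{j+1}}
+\tfrac12L^{-\beta_{j+1}}N_{\mu_{j+1}}(R).
\]
Iterating this proves the bound for $j+1$. Since $\beta_j$ increases to
$6/5$, some $\beta_j$ exceeds $1$, and we take $k=j+1$.
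\end{proof}

\section{General boundary conditions}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
A boundary coloring determines the set $b$ of boundary edges whose ends have
different colors, and
\[
\langle t_{e_1}\cdots t_{e_n}Y\rangle
=\sum_{b(\alpha)=b}Y(\alpha)\,
(t_{e_1}\otimes\dots\otimes t_{e_n})^\Omega(\alpha).
\]
Extend the fields to disjoint hexagons of radius $\rho/3$. The first bound
follows from \eqref{eq:norm} and \eqref{eq:dimension}.

For the second, let $\Theta=\sum_{k=0}^2t_{[0,\tau^k]}$, a neutral field on
$\Lambda_1$. It suffices to show that $N_\Theta(R)=O(R^{-2-c})$. Let
$(\Omega,b)$ be as in the definition of $M_\Theta(R)$. The functions
\eqref{eq:fdef} for the three edges, with $x_1=0$, add up to zero because
$\sum_k\tau^{2k}=0$. If the images of the marks are $\eps$ apart,
Theorem~\ref{thm:general} therefore gives
$\|\Theta\|_{\Omega,b}\le C_\eps R^{-a}$, for some fixed $a\in(2,9/4]$.
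Otherwise Corollary~\ref{cor:close} applies. By \eqref{eq:reduce},
\[
N_\Theta(LR)\le C_\eps R^{-a}+C\eps^cN_\Theta(R/4)+CL^{-5/2}N_\Theta(R).
\]
Put $\tilde K(R)=\sup_{1\le r\le R}r^aN_\Theta(r)$. Choosing $L$ large and
then $\eps$ small, we obtain $\tilde K(LR)\le C'+\tilde K(R)/2$ for all
large $R$. So $\tilde K$ is bounded.
\end{proof}

\end{document}
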